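\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\eps{\varepsilon}
\def\A{\mathcal A}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Partial regularity in Monge's problem]{Partial regularity in Monge's mass transfer problem with overlapping densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we prove partial regularity for the monotone optimal mapping $T$ and for the transport density in Monge's problem, in every dimension and with no separation between the densities $f$ and $g$. If they are smooth and positive on a smooth convex domain and zero is a regular value of $f-g$, which is an open and dense condition, then for every $k$ the mapping $T$ is a $C^k$ diffeomorphism between open dense sets. If they are H\"older continuous and $f-g$ changes sign at most twice on each line, then $T$ is a locally bi-H\"older homeomorphism on an open set containing almost all the mass that is moved. An example shows that with three changes of sign the singular set can have positive measure.
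\end{abstract}

\maketitle

\section{Introduction}

Let $f$ and $g$ be densities of equal mass on bounded domains $\Omega,\Omega^*\subset\R^n$. Monge's problem asks for a mapping which carries $f$ to $g$ and minimizes
$$\int|x-T(x)|f(x)\,dx .$$
Optimal mappings exist \cite{EG,CFM,TW,Am}. They move the mass along a family of segments, the transfer rays. They are not unique, but exactly one of them is monotone on the rays, and all of them have the same transport density \cite{FM}. We denote the monotone mapping by $T$ and the transport density by $\sigma$.

For many other costs the regularity of optimal mappings is well understood. They are smooth under the conditions of Ma, Trudinger and Wang \cite{MTW}. Without these conditions they are smooth outside a closed null set, by the theorems of Figalli and Kim \cite{FK} and of De Philippis and Figalli \cite{DF}; see also \cite{CL} for the dimension of this set. All these results need $D^2_{xy}c$ to be invertible, and for $c=|x-y|$ it never is.

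For Monge's cost, continuity of $T$ is known in two planar situations. Fragal\`a, Gelli and Pratelli \cite{FGP} treated disjoint convex supports, away from the endpoints of the rays. Li, Santambrogio and Wang \cite{LSW2} treated nested supports when $\{f>g\}$ or $\{f<g\}$ is convex. In \cite{LSW} the same authors considered smooth positive densities in any dimension. They bounded the eigenvalues of the Jacobian matrices of approximating mappings, showed by an example that $T$ need not be Lipschitz, and asked what regularity remains. Further losses of regularity were found by Colombo and Indrei \cite{CI} for $T$ and by Dweik \cite{Dw} for $\sigma$. For $n\ge3$ we know of no published general result which gives the continuity of $T$ or $\sigma$ on any open set.

Our first main result concerns smooth positive densities on one convex domain, the setting of the question in \cite{LSW}. If $Df\ne Dg$ wherever $f=g$, then for every $k$ the mapping $T$ is a $C^k$ diffeomorphism outside a closed nowhere dense set. In particular, the local Lipschitz continuity sought in \cite{LSW} holds on an open dense set, for an open dense set of data. The second result is that the singular set for H\"older regularity is a null set if $f-g$ changes sign at most twice on each line. This condition is weaker than the convexity assumptions of \cite{FGP,LSW2}. We then show that the singular set can have positive measure when there are three changes of sign. So the theorem of \cite{DF} has no unconditional analogue for Monge's cost, and ``nowhere dense'' cannot be improved to ``null''.

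We work directly with the potential $u$. The balance of mass along the rays is a fully nonlinear elliptic equation for the restriction of $u$ to a cross section. There are two difficulties. The equation involves the endpoints of the rays, which lie on the cut locus of $u$ and depend on $u$ in a nonlocal way. Moreover, when the densities overlap, the rays near a given ray may break into shorter ones, so that there is no single equation to start from.

As in \cite{DF}, we start from a point of twice differentiability and improve the flatness. We do this by sliding paraboloids, in the spirit of Savin \cite{Sav}, on two cross sections at once. The main point is that the endpoints can be controlled on the rays which pass through contact points (Lemma \ref{ends}). This estimate replaces the Lipschitz continuity of the distance to the cut locus \cite{LN}, which requires more regularity than we have.

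The paper is organized in the following way. In Section 2 we state the results, together with the local theorem on which they rest. The local theorem is proved in Section 3, and the main results in Section 4. Section 5 contains the counterexample, and Section 6 some remarks and open questions.

\section{Partial regularity}

Throughout, $n\ge2$ and $0<\alpha<1$. The sets $\Omega,\Omega^*$ are bounded, convex and open, in any relative position. The densities $f\in C^\alpha(\overline\Omega)$ and $g\in C^\alpha(\overline{\Omega^*})$ are nonnegative, have equal mass, and are taken to be zero outside $\Omega$ and $\Omega^*$ respectively. Put $h=f-g$. Let $P$ and $N$ be the open sets of points outside $\partial\Omega\cup\partial\Omega^*$ where $h>0$ and $h<0$.

A line which meets a convex open set crosses its boundary transversally. Hence, for affinely parametrized lines $\gamma,\tilde\gamma$ close to a fixed one which meets $P$ and $N$,
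\begin{equation}\label{H}
\int\big(|f\circ\gamma-f\circ\tilde\gamma|+|g\circ\gamma-g\circ\tilde\gamma|\big)dt\le C\sup_{[0,1]}|\gamma-\tilde\gamma|^\alpha .
\end{equation}

Fix a $1$-Lipschitz function $u$ on $\R^n$ which maximizes $\int u(g-f)$. With this sign, $u$ increases in the direction of transport. A \emph{ray} is a maximal oriented segment $[x_-,x_+]$ in the closed convex hull of $\Omega\cup\Omega^*$ with $u(x_+)-u(x_-)=|x_+-x_-|>0$. An optimal plan between $h^+$ and $h^-$ shows that
\begin{equation}\label{reach}
\text{for every $x\in P$ there is $z\in\overline N$ with } u(z)=u(x)+|z-x|,
\end{equation}
and symmetrically for the points of $N$. If a ray with direction $\nu$ continues for a length $l$ after $x$, then
\begin{equation}\label{semi}
u(\tilde x)\ge u(x)+\nu\cdot(\tilde x-x)-|\tilde x-x|^2/2l\qquad\text{for all }\tilde x .
\end{equation}
There is a similar upper bound if it extends backwards. So an interior point of a ray lies on no other ray. Also, $\nu=Du$ is Lipschitz on the compact set $E_l$ of points of rays at distance at least $l$ from both endpoints.

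We say that a property holds for \emph{almost every ray} if the union of the other rays is a null set. We use the following standard description of the rays \cite{EG,CFM,TW,FM,Am}. The endpoints form a null set, and $f=g$ a.e.\ outside the rays. For almost every ray $\{x+s\nu:s_-\le s\le s_+\}$, where $s_-<0<s_+$, there is a symmetric matrix $A$ with $A\nu=0$ such that:
\begin{itemize}
\item $I+sA>0$ for $s_-<s<s_+$, and for a.e.\ $s$ the function $u$ has a second order Taylor expansion at $x+s\nu$, with Hessian $A(I+sA)^{-1}$;
\item the conditional measure of Lebesgue measure on the ray is proportional to $J(s)\,ds$, where $J(s)=\det(I+sA)$;
\item the function $m(s)=\int_{s_-}^shJ$ is nonnegative and $m(s_+)=0$.
\end{itemize}
(For the Taylor expansion, note that by \eqref{semi} $u$ differs by $O(\dist(\cdot,E_l)^2)$ from the $C^{1,1}$ Whitney extension of $u|_{E_l}$.) We call these rays, and the points on them where the expansion holds, \emph{good}. We are free to remove a further null family from the good rays. On a good ray,
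\begin{equation}\label{T}
\sigma=\frac mJ,\qquad T(x+s\nu)=x+s'\nu,\quad\text{where}\quad\int_{s_-}^sfJ=\int_{s_-}^{s'}gJ .
\end{equation}
Outside the rays, $\sigma=0$ and $T(x)=x$. Statements on $T$ and $\sigma$ refer to suitable representatives.

\begin{theorem}\label{dense}
Let $\Omega=\Omega^*$ be a bounded convex domain whose boundary is smooth, or smooth on a relatively open dense subset. Let $f,g\in C^\infty(\overline\Omega)$ be positive, with $Df\ne Dg$ on $\Gamma=\{x\in\overline\Omega:f=g\}$. Then for every $k\ge1$ there are open dense sets $X_k,Y_k\subset\Omega$ such that $T$ is a $C^k$ diffeomorphism from $X_k$ onto $Y_k$, and $u,\sigma\in C^k(X_k)$.
\end{theorem}

By Sard's theorem, the assumption holds for an open dense set of pairs of smooth positive densities with equal mass.

For an oriented segment $I$, let $j(I)$ be the supremum of the integers $j$ such that $I$ contains points $x_1,z_1,\dots,x_j,z_j$, in this order, with $x_i\in P$ and $z_i\in N$. To say that $h$ changes sign at most twice on each line is to say that
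\begin{itemize}
\item[(\textbf S)] $j(I)\le1$ for every segment $I$.
\end{itemize}

\begin{theorem}\label{full}
Assume \emph{(\textbf S)}. Then there are open sets $U$, $X\subset U\cap\Omega$ and $Y\subset U\cap\Omega^*$ such that:
\begin{itemize}
\item[(i)] $u\in C^{2,\alpha}_{loc}(U)$, $\sigma\in C^\alpha_{loc}(U)$, and $\sigma=0$ a.e.\ outside $U$;
\item[(ii)] $T$ is a homeomorphism from $X$ onto $Y$, and $T,T^{-1}\in C^\alpha_{loc}$;
\item[(iii)] $T(x)=x$ for a.e.\ $x\in\{f>0\}\setminus X$.
\end{itemize}
If $f>0$ in $\Omega$, $g>0$ in $\Omega^*$, and $f\ne g$ a.e.\ in $\Omega\cup\Omega^*$, then $|\Omega\setminus X|=|\Omega^*\setminus Y|=0$.
\end{theorem}

Condition (\textbf S) holds when one of the sets $P,N$ does not meet the convex hull of the other. This gives

\begin{corollary}
The conclusions of Theorem \ref{full} hold if $\{f>g\}$ or $\{f<g\}$ is convex. They also hold for the uniform distributions on any two convex bodies.
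\end{corollary}

We now state the local result. A good ray $R=[x_-,x_+]$ is \emph{stable} if $1\le j(R)<\infty$, and $j(I)\le j(R)$ for all segments $I$ with endpoints close to those of $R$. By prolonging $I$ we see that, for each $x\in R$,
\begin{equation}\label{count}
j(I)+j\big((x,x_+]\big)\le j(R)
\end{equation}
whenever $I$ lies close enough to $[x_-,x]$ and its direction is close enough to that of $R$. The symmetric inequality holds near $[x,x_+]$.

An \emph{entry point} of $R$ is an interior point in $P$ which is preceded by no point of $N$. An \emph{exit point} is an interior point in $N$ which is followed by no point of $P$. Both exist, since $m\ge0$ and $m$ vanishes at the ends. Let $R^\circ$ be the union of the segments from an entry point to an exit point. Then $m=0$ outside $R^\circ$. The zeros of $m$ in $R^\circ$ lie after all entry points and before all exit points. If $x$ is such a zero, then $j((x,x_+])\ge1$.

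\begin{theorem}\label{local}
Let $R$ be a stable ray. Suppose that for some entry point $x^0$,
\begin{itemize}
\item[(\textbf A)] no zero of $m$ in $R^\circ$ is a limit of final points of good rays $R_i$ with $\dist(x^0,R_i)\to0$.
\end{itemize}
Then every compact subsegment of $R^\circ$ has a neighbourhood which is foliated by rays, and in which $u\in C^{2,\alpha}$ and $\sigma\in C^\alpha$.
\end{theorem}

\section{Proof of Theorem \ref{local}}

Let $x^1$ be an exit point. We normalize so that $x^0=0$, $x^1=e_n$, $R=\{te_n:a_*\le t\le b_*\}$ and $u(te_n)=t$. Quantities on $R$ carry the index $*$, and $m_*$ is extended by zero. The function $m_*$ is nondecreasing on $[a_*,0]$, nonincreasing on $[1,b_*]$, and positive at $0$ and $1$. Reversing the direction of transport exchanges the roles of $x^0$ and $x^1$. Everything except (\textbf A) respects this symmetry.

Write $x=(y,x_n)$. On the graph of $u$ we use the classical light cone coordinates $\tau=\frac12(u+x_n)$, $w=u-x_n$. They satisfy the algebraic identity
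\begin{equation}\label{cone}
|x-\tilde x|^2-(u-\tilde u)^2=|y-\tilde y|^2-2(\tau-\tilde\tau)(w-\tilde w).
\end{equation}
By \eqref{reach}, a piece of ray of fixed length issues from every point near $x^0$. Its direction tends to $e_n$ as the point tends to $x^0$. The situation at $x^1$ is symmetric. Hence, for $i=0,1$, the set $\{\tau=i\}$ is near $x^i$ a graph
$$\Sigma_i=\{x_n=i-\tfrac12v_i(y)\}$$
with small Lipschitz constant, and $w=v_i$ on it. Moving $x^0$ slightly backwards and $x^1$ slightly forwards preserves (\textbf A). So by Fubini's theorem we may assume that $x^0$, $x^1$ and almost all points of $\Sigma_0,\Sigma_1$ are good.

A ray $\ell$ nearly parallel to $R$ will be parametrized by $t=\tau\in[a,b]$. If it meets $\Sigma_0$ over $y$, its points and the values of $u$ on it are
\begin{equation}\label{param}
x_\ell(t)=\big(y+tp,\ t-\tfrac12v_0(y)-\tfrac t4|p|^2\big),\qquad u_\ell(t)=t+\tfrac12v_0(y)+\tfrac t4|p|^2
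\end{equation}
for some $p\in\R^{n-1}$. We use these formulas for all $t$, and put $h_\ell=h\circ x_\ell$. For the pair formed by $(x_\ell(t),u_\ell(t))$ and the point of $\Sigma_0$ over $\xi$, the quantity \eqref{cone} equals
\begin{equation}\label{E}
|\xi-y|^2+2tE_\ell(\xi),\qquad\text{where }\ E_\ell(\xi)=v_0(\xi)-v_0(y)-p\cdot(\xi-y).
\end{equation}
It is nonnegative for $t\in[a,b]$. Thus $v_0$ is semiconvex, and likewise $v_1$ is semiconcave. Also
\begin{equation}\label{dual}
v_1(\eta)\le v_0(y)+\tfrac12|\eta-y|^2,
\end{equation}
with equality exactly when the two points lie on one ray.

At a good point, $v_0$ has a second order expansion and $p=Dv_0(y)$. The function $J$ of the ray is then proportional to $J_\ell(t)=\det(I+tD^2v_0(y))$. Indeed, this is a relation between second order jets, and for smooth $v_0$ the Jacobian of $(y,t)\mapsto x_\ell(t)$ is $(1+|p|^2/4)J_\ell(t)$. Therefore
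\begin{equation}\label{balance}
m_\ell(t):=\int_a^th_\ell J_\ell\ge0,\qquad m_\ell(b)=0 .
\end{equation}

The ellipticity of \eqref{balance} takes the following form. Let $\det_+$ be the product of the positive parts of the eigenvalues. If $\tilde H\ge D^2v_0(y)$, then
\begin{equation}\label{ell}
\int_s^bh_\ell(t)\,{\det}_+(I+t\tilde H)\,dt\le0\qquad\text{for all }s\in[a,b].
\end{equation}
To see this, compare the ordered eigenvalues: the function $\chi=1_{\{t>s\}}\det_+(I+t\tilde H)/J_\ell$ is nonnegative and nondecreasing on $(a,b)$. The integral in \eqref{ell} is $\int m_\ell'\chi$, and the integral of $m_\ell'$ over each superlevel set of $\chi$ is nonpositive.

\subsection*{The iteration}
For a quadratic polynomial $q$ on $\R^{n-1}$ with $I+D^2q>0$, put
$$\Phi_q(y)=y+Dq(y),\qquad\hat q(\eta)=\min_y\big(q(y)+\tfrac12|\eta-y|^2\big).$$
Then $\hat q\circ\Phi_q=q+\frac12|Dq|^2$. We call $q$ an \emph{$\eps$-approximation in $B_r(y_0)$} if
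$$-\eps r^2\le(v_1-\hat q)\circ\Phi_q\le v_0-q\le\eps r^2\qquad\text{in }B_r(y_0).$$
The middle inequality always holds, by \eqref{dual}. Let $H_*=D^2v_0(0)$ and $q_*(y)=\frac12H_*y\cdot y$. Since $x^0$ and $x^1$ are good, $v_0-q_*$ and $v_1-\hat q_*$ are $o(|y|^2)$. Define
$$\A(s)=\int_s^{b_*}m_*(t)(I+tH_*)^{-2}dt,\qquad\A=\A(a_*).$$
The integral converges, because $m_*$ vanishes to second order at an endpoint where $J_*=0$. For $s\le1$ we have $0<\A(1)\le\A(s)\le\A$.

A constant $\theta\in(0,\frac14)$, depending only on $\A$ and $\alpha$, will be fixed below. Given a small $\delta>0$, choose $r_0\le\delta$ so that $q_*$ is a $\theta\delta$-approximation in $B_\rho(y_0)$ whenever $\rho\le r_0$ and $|y_0|\le\rho/\theta$. Put
$$r_1=(\delta^2r_0)^{1/\alpha},\qquad\eps(\rho)=\delta\min(1,\rho/r_1)^\alpha .$$
Note that
\begin{equation}\label{scales}
s^\alpha/r_0=\delta\eps(s),\qquad\eps(\rho)(s/\rho)^\alpha\le\eps(s)\qquad\text{for }s\le r_1,\ \rho>0 .
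\end{equation}

\begin{lemma}\label{iterate}
If $\delta$ is small, then for all $|y_0|\le r_1$ and $\rho\le r_0$ there is an $\eps(\rho)$-approximation $q_\rho$ in $B_\rho(y_0)$.
\end{lemma}

For $\rho\ge\theta r_1$ we take $q_\rho=q_*$. So we fix $y_0$ and $r\le r_1$, assume that $q_\rho$ exists for all $\rho\ge r$, and must construct $q_{\theta r}$. Write
$$q=q_r,\quad\eps=\eps(r),\quad H=D^2q,\quad M=I+H,\quad J(t)={\det}_+(I+tH),$$
and let $\lambda$ be the largest eigenvalue of $H$. We have $|q_\rho-q_{2\rho}|\le C\eps(\rho)\rho^2$ in $B_\rho(y_0)$. Summing over dyadic scales gives $|H-H_*|\le C\delta$ and, for $r\le\rho\le r_0$, $|Dq_\rho(y_0)-Dq(y_0)|\le C\delta\rho$. The same summation gives
\begin{equation}\label{tail}
|v_0-q|\le C\eps(\rho)\rho^2\ \text{ in }B_\rho(y_0),\qquad|v_1-\hat q|\le C\eps(\rho)\rho^2\ \text{ in }B_{c\rho}(\Phi_q(y_0)).
\end{equation}
For $z\in\overline B_1$ set
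$$W^0(z)=\frac{(v_0-q)(y_0+rz)}{\eps r^2},\qquad W^1(z)=\frac{(v_1-\hat q)(\Phi_q(y_0+rz))}{\eps r^2}.$$
Then $-1\le W^1\le W^0\le1$.

We call $z\in B_{3/4}$ an \emph{upper contact point of order $K$} if the corresponding point of $\Sigma_0$ is good and
$$W^0(\zeta)\le W^0(z)+DW^0(z)\cdot(\zeta-z)+K|\zeta-z|^2\qquad\text{for }\zeta\in B_1 .$$
The ray through this point is an \emph{upper contact ray}. Lower contact points and rays are defined in the same way, with $\Sigma_1$ and $-W^1$. From now on, $o(1)$ denotes a quantity which tends to zero with $\delta$ for each fixed $K$, uniformly in $y_0$, $r$ and the contact points.

At a contact point $|DW^i|\le C_K$, so the ray has $p=Dq(y_0+rz)+O(\eps r)$. Hence, for bounded $t$, any two contact rays satisfy $|x_\ell-x_{\ell'}|\le C_Kr$, and each satisfies $|x_\ell(t)-te_n|\le C_Kr_1$. Since $R$ is maximal, $a\ge a_*-o(1)$ and $b\le b_*+o(1)$. For an upper contact ray,
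\begin{equation}\label{upper}
2E_\ell(\xi)\le\big(\lambda+C_K\eps(\rho)\big)|\xi-y|^2\qquad\text{if }|\xi-y|\le\rho,\quad r\le\rho\le r_0/2 .
\end{equation}
This is the contact condition if $\xi\in B_r(y_0)$. Otherwise $|\xi-y|\ge r/4$, and it follows from \eqref{tail}.

The next lemma says that an upper contact ray starts early enough to collect as much mass as its neighbours.

\begin{lemma}\label{ends}
Let $\ell$ be an upper contact ray of order $K$. Let $\ell'$ be a ray which meets $\Sigma_0$ and $\Sigma_1$, with $|x_\ell-x_{\ell'}|\le C_Ks$ on $[0,1]$, where $r\le s\le r_1$. Then their initial times $a,a'$ satisfy
$$\int_{a'}^0h_{\ell'}J\le\int_a^0h_\ell J+o(1)\,\eps(s).$$
\end{lemma}

\begin{proof}
Constants may depend on $K$. We increase $a'$ until $\bar x=x_{\ell'}(a')\in\overline P$, which does not decrease the left hand side. By \eqref{count}, $j=0$ on the part $t\le0$ of $\ell$. As $m_\ell\ge0$, it follows that $h_\ell\ge0$ on $[a,0]$. By \eqref{H} and \eqref{scales} we may replace $h_{\ell'}$ by $h_\ell$. It therefore suffices to prove
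\begin{equation}\label{goal}
\int_{a'}^tJ\le o(1)\,\eps(s)\qquad\text{whenever }a'<t<a\text{ and }x:=x_\ell(t)\in P .
\end{equation}

As $x$ is not on the ray $\ell$, we have $u(x)>u_\ell(t)$. Take $z\in\overline N$ as in \eqref{reach}. Let $\nu'$ be the direction of $\ell'$, and write $z-\bar x=|z-\bar x|\omega$ with $|\omega|=1$. If $z=\bar x$ we take $\omega=-\nu'$. Since $u(z)\le u(\bar x)+|z-\bar x|$,
$$u_\ell(t)-u(\bar x)<|z-\bar x|-|z-x|\le\omega\cdot(x-\bar x).$$
On the other hand, apply \eqref{semi} to the points $x_{\ell'}(0)$ and $x_\ell(0)$. Since the direction $\nu$ of $\ell$ satisfies $1-\nu\cdot\nu'\le Cs^2$, we get
$$u_\ell(t)-u(\bar x)\ge\nu'\cdot(x-\bar x)-Cs^2 .$$
Now $x-\bar x=L\nu'+O(s)$ with $L\ge t-a'$. With $\phi=|\omega-\nu'|$, the two inequalities give $(t-a')\phi^2\le C(s\phi+s^2)$. As $t-a'$ is bounded,
\begin{equation}\label{first}
t-a'\le Cs/\rho,\qquad\text{where }\rho=\phi+s .
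\end{equation}
Fix a small $c>0$. If $\rho\ge cr_0$, then \eqref{goal} follows from \eqref{first} and \eqref{scales}.

Suppose that $\rho<cr_0$. Then $[\bar x,z]$ is nearly parallel to $R$, and an arbitrarily small perturbation of it has $j\ge1$. By \eqref{count}, $z$ must lie a fixed distance beyond $x^0$. Moreover $z$ is within $C\rho$ of the line of $\ell$, and $x$ lies on this line before $\Sigma_0$. So $[x,z]$ meets $\Sigma_0$ at a point $\hat x$ over some $\xi$ with $|\xi-y|\le C\rho\le r_0/2$. Since $u(\hat x)>u_\ell(t)+|\hat x-x|$, the quantity \eqref{E} is negative. By \eqref{upper},
$$1+t\lambda\le C\eps(\rho).$$
In particular $\lambda$ is bounded below by a positive constant. Hence $J\le C\eps(\rho)$ on $[a',t]$, and $J=0$ to the left of $t-C\eps(\rho)$. With \eqref{first} and \eqref{scales} we obtain
$$\int_{a'}^tJ\le C\eps(\rho)\min\Big(\eps(\rho),\frac s\rho\Big)\le C\eps(\rho)^{2-\alpha}\Big(\frac s\rho\Big)^\alpha\le C\delta^{1-\alpha}\eps(s).\qedhere$$
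\end{proof}

\begin{lemma}\label{contact}
Let $z$ be an upper and $z'$ a lower contact point of order $K$. Let $\ell,\ell'$ be their rays, with time intervals $[a,b]$ and $[a',b']$. For small $\delta$:
\begin{itemize}
\item[(i)] $m_*=o(1)$ at each of $a,b,a',b'$;
\item[(ii)] $b>1$;
\item[(iii)] $\tr\big[\A(a')\big(D^2W^0(z)-D^2W^1(z')\big)\big]\ge-o(1)$, and $|D^2W^0(z)|+|D^2W^1(z')|\le C_K$.
\end{itemize}
If $a'\le0$, then $\A(a')=\A+o(1)$.
\end{lemma}

\begin{proof}
Lemma \ref{ends}, applied to $\ell$ and $R$ with $s=r_1$, gives $m_*(a)=o(1)$. Inequality \eqref{ell} with $\tilde H=H+2K\eps I$ gives $m_*(b)\le m_*(a)+o(1)$. The ray $\ell'$ is treated symmetrically. This proves (i) and the last assertion. Then (ii) follows from (\textbf A).

For (iii), let $Q\ge D^2W^0(z)$ and $Q'\le D^2W^1(z')$ be matrices bounded by $C_K$. Put
\begin{align*}
\tilde J(t)&={\det}_+\big(I+t(H+\eps Q)\big),\\
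\tilde J'(t)&=\det M\,{\det}_+\big(I+(t-1)(HM^{-1}+\eps M^{-1}Q'M^{-1})\big).
\end{align*}
Let $\bar a=a$ if $a'<0$, and $\bar a=a'$ otherwise. By \eqref{ell} and its symmetric version,
$$\int_{\bar a}^bh_\ell\tilde J\le0\le\int_{a'}^{b'}h_{\ell'}\tilde J' .$$
We use Lemma \ref{ends} for $t\le0$ (if $a'<0$), its symmetric version for $t\ge1$, and \eqref{H} in between. This gives
$$\int_{a'}^{b'}h_{\ell'}J\le\int_{\bar a}^bh_\ell J+o(1)\,\eps .$$
Therefore
\begin{equation}\label{quot}
\int_{\bar a}^bh_\ell\,\frac{\tilde J-J}\eps\le\int_{a'}^{b'}h_{\ell'}\,\frac{\tilde J'-J}\eps+o(1).
\end{equation}

Consider a sequence $\delta\to0$ along which $Q$, $Q'$ and $a'$ converge, and let $s=\lim a'$. By (i), $m_*(s)=0$. By (i) and (ii), both $h_\ell1_{[\bar a,b]}$ and $h_{\ell'}1_{[a',b']}$ tend to $h_*1_{[s,b_*]}$ in $L^1$. The quotients in \eqref{quot} are bounded, since $\det_+$ is locally Lipschitz. On $(a_*,b_*)$ they converge to
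$$J_*\tr\big[G(t)Q\big]\quad\text{and}\quad J_*\tr\big[(G(t)-G(1))Q'\big],\qquad\text{where }G(t)=t(I+tH_*)^{-1}.$$
Now $h_*J_*=m_*'$ and $G'=(I+tH_*)^{-2}$, and $m_*G$ vanishes at $s$ and at $b_*$. Integrating by parts in the limit of \eqref{quot}, we conclude that $\tr[\A(a')(Q-Q')]\ge-o(1)$.

Suppose that the trace in (iii) is less than $-\kappa$ along a sequence $\delta\to0$, where $0<\kappa<1$. Move $(Q,Q')$ linearly from $(D^2W^0(z),D^2W^1(z'))$ towards $(2KI,-2KI)$ until $\tr[\A(a')(Q-Q')]=-\kappa$. Since $Q\le2KI$ and $Q'\ge-2KI$, these matrices are bounded, and we have a contradiction. The bound on the Hessians follows from the trace inequality for the same reason.
\end{proof}

\begin{lemma}\label{limit}
Along a subsequence of any sequence $\delta\to0$, the functions $W^0$ and $W^1$ converge uniformly in $B_{1/2}$ to the same smooth function $W$, and $\tr(\A D^2W)$ is constant.
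\end{lemma}

\begin{proof}
We use the following standard facts on semiconvex functions. On a set where the function is touched from above by paraboloids of a fixed opening, its gradient is Lipschitz. The derivative of this gradient is a.e.\ the pointwise Hessian. So the area formula applies to the mapping from contact points to vertices. In particular there are contact points of both kinds of some universal order.

\emph{Step 1: most points are contact points.} Fix a lower contact point of universal order and put $\A'=\A(a')$. By Lemma \ref{contact}, $\tr(\A'D^2W^0)\ge-C$ at all upper contact points of a given order, once $\delta$ is small. Here $C$ does not depend on the order. For large $K$, let $G^0$ be the set of maximum points in $\overline B_1$ of the functions
$$W^0(z)-\tfrac K2(\A')^{-1}(z-\zeta)\cdot(z-\zeta),\qquad\zeta\in\overline B_{2/3}.$$
At such a point $|z-\zeta|\le CK^{-1/2}$ and $\zeta=z-K^{-1}\A'DW^0(z)$. The area formula and the inequality of arithmetic and geometric means give
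$$|B_{2/3}|\le\int_{G^0}\det\big(I-K^{-1}\A'D^2W^0\big)\le(1+C/K)|G^0| .$$
Hence $|B_{2/3}\setminus G^0|\le CK^{-1/2}$.

By Lemma \ref{contact}(ii), the ray of a.e.\ $z\in G^0$ crosses $\Sigma_1$ at an interior point. This point corresponds to
$$\Psi(z)=z+\eps M^{-1}DW^0(z).$$
The mapping $\Psi$ is injective, moves points by $o(1)$, and has Jacobian $1+o(1)$. Let $\mathcal N$ be the set of $z\in B_{2/3}$ whose point on $\Sigma_1$ is not interior to a ray coming from $\Sigma_0$. Since $K$ is arbitrary, we find that $|\mathcal N|\to0$.

Define $G^1$ in the same way, with $-W^1$, the matrix $\A$, and vertices in $\overline B_{3/5}$. By Lemma \ref{contact}, the Jacobian of the vertex mapping is at most $1+C/K$ a.e.\ on $G^1\setminus\mathcal N$, and at most $C_K$ a.e.\ on $G^1\cap\mathcal N$. Consequently
\begin{equation}\label{most}
|B_{3/5}\setminus(G^0\cap G^1)|\le CK^{-1/2}+o(1).
\end{equation}

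\emph{Step 2: the two limits agree a.e.} For a.e.\ $z\in G^0\cap G^1$ we have
$$W^0(z)\le W^1(\Psi(z))\le W^1(z)+C_K\eps .$$
The first inequality holds because \eqref{dual} is an equality along the ray. The second holds because $|DW^1(z)|\le C_K$, and $D^2W^1\le C/\eps$ by semiconcavity.

Pass to a subsequence along which the graphs of $W^0$ and $W^1$ converge in the Hausdorff distance. Let $\overline W$ be the upper envelope of the first limit, and $\underline W\le\overline W$ the lower envelope of the second. If the last display holds at $z\in G^0\cap G^1$ for infinitely many indices, then the touching paraboloids show that $\overline W(z)=\underline W(z)$. By \eqref{most}, $\overline W=\underline W$ a.e.\ in $B_{3/5}$.

\emph{Step 3: the equation.} Let $\varphi,\varphi'$ be quadratic polynomials. Suppose that $\overline W-\varphi$ has a strict local maximum and $\underline W-\varphi'$ has a strict local minimum, at two points of $B_{3/5}$. Add small linear functions to $\varphi'$, and consider the nearby minimum points of $W^1-\varphi'$. Almost all of them are lower contact points of a fixed order. By the Hessian bound and the area formula, their measure is bounded below as $\delta\to0$. So one of them is outside $\mathcal N$, and there $D^2W^1\ge D^2\varphi'$. Likewise there is an upper contact point where $D^2W^0\le D^2\varphi$. Lemma \ref{contact} gives $\tr(\A D^2\varphi)\ge\tr(\A D^2\varphi')$.

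Hence there is a constant $c$ such that $\tr(\A D^2\overline W)\ge c\ge\tr(\A D^2\underline W)$ in the viscosity sense. After a linear change of variables and the subtraction of a quadratic polynomial, $\overline W$ is subharmonic and $\underline W$ is superharmonic. Each is everywhere the limit of its averages over small balls. By Step 2 they coincide everywhere in $B_{3/5}$. So they are smooth, and the convergence is locally uniform.
\end{proof}

\begin{proof}[Proof of Lemma \ref{iterate}]
Since $|W|\le1$, the second order Taylor polynomial $\pi$ of $W$ at $0$ satisfies $|W-\pi|\le C_0\theta^3$ in $B_\theta$, where $C_0$ depends only on $\A$. Fix $\theta$ with $C_0\theta^3\le\frac12\theta^{2+\alpha}$.

Suppose that $q_{\theta r}$ fails to exist along a sequence $\delta\to0$. Apply Lemma \ref{limit}, and put $\tilde q(y)=q(y)+\eps r^2\pi(z)$, where $y=y_0+rz$. We have $\hat q\circ\Phi_{\tilde q}=q+\frac12|D\tilde q|^2+O(\eps^2r^2)$. Therefore
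$$\frac{v_0-\tilde q}{\eps r^2}=W^0(z)-\pi(z),\qquad\frac{(v_1-\hat{\tilde q})\circ\Phi_{\tilde q}}{\eps r^2}=W^1(z+O(\eps))-\pi(z)+O(\eps).$$
For small $\delta$ both are bounded by $\theta^{2+\alpha}$ in $B_\theta$. So we can take $q_{\theta r}=\tilde q$, a contradiction.
\end{proof}

We can now finish the proof of Theorem \ref{local}. By Lemma \ref{iterate} and the usual characterization of H\"older spaces by polynomial approximation, $v_0\in C^{2,\alpha}(B_{r_1})$. Moreover $|D^2v_0-H|\le C\eps(r)$ in $B_r(y_0)\cap B_{r_1}$, with $C$ independent of $\delta$. Letting $\rho\to0$ in Lemma \ref{iterate}, we see that \eqref{dual} is an equality for $\eta=y+Dv_0(y)$. So the ray over every $y\in B_{r_1}$ reaches $\Sigma_1$. We index it by $y$. With $B=B_{r_1/8}$, the mapping $(y,t)\mapsto x_y(t)$ is a $C^{1,\alpha}$ diffeomorphism of $B\times(0,1)$ onto an open set, which we call a \emph{tube}. In the tube $Du$ is the direction of the rays, so $u\in C^{2,\alpha}$.

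For good $y,\tilde y\in B$, take $y_0=y$ and $r=2|y-\tilde y|$. Both points are then upper contact points, of an order independent of $\delta$, and $J_y$ and $J_{\tilde y}$ differ from $J$ by $O(\eps(r))$ on their rays. Lemma \ref{ends}, applied in both directions, gives
$$|m_y(0)-m_{\tilde y}(0)|\le C\eps(r)\le C'|y-\tilde y|^\alpha .$$
Together with \eqref{H}, this shows that $\sigma=m_y(t)/J_y(t)$ is $C^\alpha$ in the tube.

Finally, the tube contains all the zeros of $m$ in $R^\circ$, and it contains no endpoint of a ray. Thus (\textbf A) holds for every entry point, and the argument applies to all choices of $x^0$ and $x^1$. Theorem \ref{local} is proved. \qed

\begin{remark}\label{weak}
Condition (\textbf A) was used only in Lemma \ref{contact}(ii), hence only for upper contact rays. Suppose that $x_-\in P$ and $J_*(a_*)>0$. Then these rays have the following properties: $a=a_*+o(1)$, $J_\ell(a)>0$, and from $x_\ell(a)$ there issues a second ray, whose length and angle with $R$ are bounded below.

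The first two follow from Lemma \ref{contact}(i) and from $D^2v_0(y)\le H+2K\eps I$. For the third, fix $\lambda'$ larger than the eigenvalues of $H_*$, with $1+a_*\lambda'>0$. Then $2E_\ell(\xi)\le\lambda'|\xi-y|^2$ in a fixed neighbourhood of $0$. This follows from \eqref{upper} if $|\xi-y|\le r_0/2$, and otherwise from the Taylor expansion of $v_0$ at $0$. For $t<a$ close to $a$, the segment $[x,z]$ in the proof of Lemma \ref{ends} therefore cannot meet $\Sigma_0$ over this neighbourhood. So its angle with $R$ is bounded below. Now let $t\to a$.
\end{remark}

\section{Proof of Theorems \ref{dense} and \ref{full}}

We call a stable ray \emph{regular} if the conclusion of Theorem \ref{local} holds for it. Let $U$ be the union of all tubes.

\begin{lemma}\label{map}
There are open sets $X\subset U\cap\Omega$ and $Y\subset U\cap\Omega^*$ such that $T:X\to Y$ is a homeomorphism with $T,T^{-1}\in C^\alpha_{loc}$. On a regular ray, a.e.\ point where $m>0$ and $f>0$ lies in $X$, and a.e.\ point where $m>0$ and $g>0$ lies in $Y$.
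\end{lemma}

\begin{proof}
In a tube, the relation $T(x_y(t))=x_y(t')$ in \eqref{T} reads
\begin{equation}\label{implicit}
m_y(0)+\int_0^t(f\circ x_y)J_y-\int_0^{t'}(g\circ x_y)J_y=0 .
\end{equation}
Consider all solutions, in all tubes, with $f(x_y(t))>0$ and $g(x_y(t'))>0$. Let $X$ and $Y$ consist of the corresponding points $x_y(t)$ and $x_y(t')$. The left hand side of \eqref{implicit} is $C^\alpha$ in $y$. Near such a solution, its derivatives in $t$ and $t'$ are bounded away from zero. So $X$ and $Y$ are open, and \eqref{implicit} defines local homeomorphisms which are $C^\alpha$ together with their inverses. They agree a.e.\ with $T$, and their inverses agree a.e.\ with the monotone mapping from $g$ to $f$. Hence they fit together to a homeomorphism.

On a regular ray, $T$ carries $fJ$ to $gJ$. So $g(T(x))>0$ for a.e.\ $x$ with $f(x)>0$. If also $m>0$ at $x$, then $t'>t$ and $m(t')=\int_t^{t'}fJ>0$. Thus $[x,T(x)]\subset R^\circ$ and $x\in X$. The statement for $Y$ is symmetric.
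\end{proof}

\begin{proof}[Proof of Theorem \ref{full}]
By (\textbf S), every good ray with $m\not\equiv0$ is stable and has $j=1$. Then $m>0$ on $R^\circ$, so (\textbf A) holds and the ray is regular. Now apply Lemma \ref{map}. Observe that $T(x)=x$ at $f$-a.e.\ point where $\sigma=0$, and that $\sigma>0$ a.e.\ in $P\cup N$.
\end{proof}

For the rest of the section we make the assumptions of Theorem \ref{dense}. When we differentiate $h$, we use a smooth extension across $\partial\Omega$. We first prove a result of Sard type. At interior points of rays it follows from the area formula, but we need it at the endpoints too.

\begin{lemma}\label{sard}
Almost every ray is transversal to $\Gamma$ at all common points, including its endpoints.
\end{lemma}

\begin{proof}
Suppose not. By Lusin's theorem there are a compact set $F\subset E_l$ of positive measure and a continuous function $\beta$ on $F$ such that $e(x)=x+\beta(x)\nu(x)$ lies on the ray of $x$ and
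\begin{equation}\label{tangent}
h(e)=0,\qquad V\cdot\nu=0,\qquad\text{where }V(x)=Dh(e(x))\ne0 .
\end{equation}
At a.e.\ point of $F$, the mapping $\nu|_F$ has the symmetric derivative $A=D^2u$.

We recall a classical fact. For a measurable function on a subset of a line, the points at which the difference quotients tend to infinity in absolute value form a null set. (This set is a countable union of sets on which the function has a Lipschitz inverse with zero derivative.) So for a.e.\ $x\in F$ and each coordinate vector $\xi$, some sequence of difference quotients of $\beta$ in the direction $\xi$ has a finite limit $\dot\beta$. Differentiating \eqref{tangent} along this sequence gives
\begin{equation}\label{diff}
V\cdot(I+\beta A)\xi=0,\qquad D^2h\big[(I+\beta A)\xi+\dot\beta\nu,\nu\big]+V\cdot A\xi=0 .
\end{equation}
Hence $(I+\beta A)V=0$, and in particular $V\cdot AV\ne0$. If $D^2h[\nu,\nu]=0$, the second identity extends by linearity to $\xi=V$, which is impossible. So $D^2h[\nu,\nu]\ne0$ a.e.\ in $F$. By the implicit function theorem we may shrink $F$ so that $\beta$ is a smooth function of $(x,\nu(x))$ on $F$.

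Extend $V$ to a Lipschitz vector field. By Fubini's theorem it has an integral curve $x(s)$ such that the above holds at $x(0)$, and $0$ is a density point of $S=\{s:x(s)\in F\}$. Write $e(s)=e(x(s))$. By \eqref{diff} with $\xi=V$, we have $e(s)=e(0)+\dot\beta s\nu+o(s)$ on $S$, with $\dot\beta\ne0$. As $h(e(s))=h(e(0))=0$, Taylor's formula gives
$$(e(s)-e(0))\cdot V(x(s))=cs^2+o(s^2),\qquad c\ne0 .$$
For $\varrho,s\in S$ put
$$\psi_\varrho(s)=\tfrac12|x(s)-e(\varrho)|^2-\tfrac12\big(u(x(s))-u(e(\varrho))\big)^2 .$$
Then $\psi_\varrho\ge0$ and $\psi_\varrho(\varrho)=0$. Let $s,s'\in S$ and $\varrho\in\{s,s'\}$. Since $V\perp\nu$, we have $u(x(s'))-u(x(s))=O(|s'-s|^2)$ by \eqref{semi}. Therefore
$$\big[\psi_0(s')-\psi_0(s)\big]-\big[\psi_\varrho(s')-\psi_\varrho(s)\big]=\big(c\varrho^2+o(\varrho^2)\big)(s'-s)+O\big(|\varrho||s'-s|^2\big).$$
The second bracket is nonnegative for $\varrho=s$ and nonpositive for $\varrho=s'$. For small $s\in S$, we sum over a partition of the interval from $0$ to $s$ by points of $S$, with mesh $o(|s|)$. The two choices of $\varrho$ give $\psi_0(s)=cs^3/3+o(|s|^3)$. This is negative on one side of $0$, a contradiction.
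\end{proof}

From now on all good rays are assumed transversal to $\Gamma$. Then they are stable. Indeed, $h$ has finitely many zeros on such a ray, all simple. A nearby segment can only gain a negative interval at its beginning or a positive one at its end, and this does not increase $j$.

\begin{lemma}\label{density}
Every ball $O\subset\subset P\cup N$ meets a regular ray.
\end{lemma}

\begin{proof}
By symmetry let $O\subset\subset P$. Among the good rays meeting $O$, choose $R$ with the least $j$. Let $x\in O$ be an interior point of $R$. A good ray passing near $x$ reaches $\overline N$, by \eqref{reach}. So it is nearly parallel to $R$ and lies near $R$. Moreover it has $j\ge j(R)$.

If $x$ is an entry point, then \eqref{count} shows that such a ray cannot end near a zero of $m$ in $R^\circ$. So (\textbf A) holds with $x^0=x$.

Otherwise choose $z\in R\cap N$ and $\bar x\in R\cap P$ such that the oriented open segment $(z,\bar x)$ contains $x$ and all zeros of $m$ in $R^\circ$. By \eqref{count} and its symmetric version, the good rays passing near $x$ contain segments close to $[z,\bar x]$. By passing to the limit, such a segment passes through every point near $x$. By invariance of domain, a neighbourhood of $(z,\bar x)$ consists of interior points of rays. So (\textbf A) holds again.
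\end{proof}

By Lemmas \ref{map} and \ref{density}, $X$ and $Y$ are dense in $\Omega$. To obtain higher regularity we must describe the endpoints. Consider a tube with base $B$, and let $a(y)$ be the initial time of the ray over $y$. It is a lower semicontinuous function. Call an endpoint \emph{focal} if $J$ vanishes there. Near a nonfocal endpoint, the lines of the tube foliate an open set. On it \eqref{param} defines a function $u_1$, the \emph{continuation} of $u$ along the tube. If $v_0\in C^{k,\alpha}$ with $k\ge2$, then $u_1\in C^{k,\alpha}$, because $Du_1$ is the direction of the lines.

\begin{lemma}\label{structure}
Every ball in $B$ contains a ball on which one of the following holds.
\begin{itemize}
\item[(a)] All initial points are focal, and the largest eigenvalue of $D^2v_0$ has constant multiplicity.
\item[(b)] Almost all rays start, transversally, on a fixed smooth piece of $\Gamma$ or of $\partial\Omega$.
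\item[(c)] The rays start, transversally, on a hypersurface $\{u_1=u_1^*\}$, where $Du_1\ne Du_1^*$. Here $u_1$ is the continuation along the tube, and $u_1^*$ is the continuation along a second tube, both at nonfocal points.
\end{itemize}
The same is true for the final points.
\end{lemma}

\begin{proof}
Consider the three sets of $y$ for which the initial point is focal, the initial point is on $\partial\Omega$, or the part $t\le0$ of the ray meets $\Gamma$. They are closed.

If the first has interior in the given ball, we get (a), since the multiplicity is upper semicontinuous. Otherwise we shrink the ball to avoid it. If the second now has interior, the initial points cover an open part of $\partial\Omega$, and we get (b). If the third has interior, we again get (b), near any good ray in that interior. Indeed, good rays are transversal to $\Gamma$ and have $h\ge0$ for $t\le0$, so for $t\le0$ they can meet $\Gamma$ only at their initial point.

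In the remaining case we avoid all three sets. By Baire's theorem we can choose a continuity point of $a$. Let $\bar x$ and $\bar\nu$ be the initial point and the direction of its ray. This ray lies in $P$ until it crosses $\Sigma_0$. So there is $\kappa>0$ with the following property: if $x$ is near $\bar x$, and the segment $[x,z]$ in \eqref{reach} has direction within $2\kappa$ of $\bar\nu$, then it belongs to a ray of the tube and $u(x)=u_1(x)$. Consequently, near $\bar x$,
$$u=\max(u_1,u_2),\qquad u_2(x)=\max\Big\{u(z)-|z-x|:\ z\in\overline N,\ \Big|\frac{z-\bar x}{|z-\bar x|}-\bar\nu\Big|\ge\kappa\Big\}.$$
The function $u_1-u_2$ increases at a definite rate in the direction $\bar\nu$. So $S=\{u_1=u_2\}$ is a Lipschitz hypersurface. It is the set of initial points of the rays of the tube near $\bar x$. From each of its points there issues at least one other ray, which we call a \emph{partner}. Where $S$ has a tangent plane, \eqref{semi} shows that the direction of a partner has the same tangential component as $Du_1$. At such a point the partner is unique.

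Let $x$ be an interior point of a partner with direction $\nu$. Its initial point is $e=x-s\nu$, where
$$u_1(x-s\nu)=u(x)-s .$$
As $\nu\ne Du_1(e)$, the implicit function theorem applies. So the partners can be divided into countably many families, each parametrized by a subset of a transversal hyperplane, on which $e$ is Lipschitz. We have $de=(I-sD^2u)dx-\nu\,ds$ and $(\nu-Du_1)\cdot de=0$. Hence $de$ has rank $n-1$ exactly when the initial point is not focal.

Let $\mathcal P$ be the family of good partners with nonfocal initial point. The initial points of all partners cover $S$, so by the area formula $\mathcal P$ has positive measure. By the same formula, almost every member of $\mathcal P$ starts at a point where $S$ has a tangent plane. We discard the other members from the good rays.

Choose $R^*\in\mathcal P$ with the least $j$, and let $x^*$ be its initial point. Exactly two rays issue from $x^*$. We run the proof of Theorem \ref{local} for $R^*$. By Remark \ref{weak}, an upper contact ray starts at a nonfocal point near $x^*$. From this point issues a second ray, whose length and angle with $R^*$ are bounded below. That ray must be nearly parallel to the other ray from $x^*$, so it belongs to the first tube. Hence the upper contact ray is in $\mathcal P$ and has $j\ge j(R^*)$. By \eqref{count} it cannot end near a zero of $m$ in $(R^*)^\circ$. This is all that was needed of (\textbf A), and so $R^*$ is regular.

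Let $u_1^*$ be the continuation along a tube around $R^*$. Near $x^*$, every segment in \eqref{reach} belongs to one of the two tubes. Thus $u=\max(u_1,u_1^*)$ there, and we have (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{dense}]
We show by induction on $k\ge2$ that, in every tube, $v_0\in C^{k,\alpha}_{loc}$ on an open dense subset of the base. The case $k=2$ is known.

Assume the statement for $k$, and take a ball in the base of a tube. Shrink it so that Lemma \ref{structure} applies at both ends. In case (c), the hypersurface puts the rays of the two tubes in homeomorphic correspondence. So by the induction hypothesis we can shrink the ball until $u_1$ and $u_1^*$, and hence the hypersurface, are $C^{k,\alpha}$.

In cases (b) and (c), the initial time is thus a $C^{k,\alpha}$ function of $(y,v_0,Dv_0)$, for a.e.\ $y$. In case (a) it equals $-1/\lambda(D^2v_0)$, where $\lambda$ is the mean of the top cluster of eigenvalues. This is locally a smooth function of the matrix. The final time is treated in the same way. So \eqref{balance} gives, a.e.\ and then by continuity everywhere,
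$$F(y,v_0,Dv_0,D^2v_0):=\int_a^bh(x_y(t))\det(I+tD^2v_0)\,dt=0,\qquad F\in C^{k,\alpha}.$$
The limits of integration depend on $D^2v_0$ only in case (a), and then the integrand vanishes at that limit. Hence, on a good ray, the derivative of $F$ with respect to the Hessian is
$$\int_a^bm_y'(t)\,t(I+tD^2v_0)^{-1}dt=-\int_a^bm_y(t)(I+tD^2v_0)^{-2}dt<0 .$$
The equation is therefore elliptic near this ray, and $v_0\in C^{k+1,\alpha}$ there by Schauder theory \cite[Lemma 17.16]{GT}. This completes the induction.

It follows that for each $k$ the functions $v_0$, $D^2v_0$ and $m_y(0)$ are $C^k$ on an open dense subset of the base of every tube. Over this subset $u$ and $\sigma$ are $C^k$, and by \eqref{implicit} $T$ is a local $C^k$ diffeomorphism. Let $X_k$ be the corresponding open dense part of $X$, and put $Y_k=T(X_k)$.
\end{proof}

\section{A counterexample to regularity outside a null set}

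We now show that (\textbf S) cannot be removed from Theorem \ref{full}, even under the assumptions of Theorem \ref{dense}. As in \cite{LSW}, we first choose the rays and then fit the densities to them. Our rays break into three pieces inside a sequence of thin strips.

\begin{theorem}\label{example}
Let $\Omega=(0,1)^{n-1}\times(-1,1)$ and $g=1$. There is a positive $f\in C^\infty(\overline\Omega)$ of the same mass with the following properties. The function $f-g$ vanishes exactly on three parallel hyperplanes, with nonzero gradient. There is a compact set of positive measure in $\Omega$, near no point of which $T$ or $\sigma$ has a continuous representative.
\end{theorem}

\begin{proof}
By taking products it suffices to treat $n=2$. Let $h_0(t)=t(\frac12-t^2)$. Then
$$\int_0^1h_0=0,\qquad\int_0^1th_0=-\tfrac1{30}.$$
Let $\mathcal C\subset(0,1)$ be a Cantor set of positive measure, with gaps $(c_i-3l_i,c_i+3l_i)$. Fix a gap and omit the index. For small $\eta>0$ put
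$$v(y)=-\eta\big((y-c)^2-l^2\big)^2,\qquad|y-c|\le3l .$$
Define $x_y(t)$ and $u_y(t)$ by \eqref{param}, with $v_0=v$ and $p=v'$. The mapping $(y,t)\mapsto x_y(t)$ is close to the identity, and it fixes the two lines $y=c\pm l$.

In the strip $|x_1-c|<l$ we set $u=-x_2$ where $|x_2|\le-v(x_1)/2$. Above this region we set $u(x_y(t))=u_y(t)$, $t\ge0$, and we extend $u$ as an odd function of $x_2$. Outside all the strips we set $u=x_2$. Then $u$ is Lipschitz and $|Du|=1$ a.e. Outside the strips the rays are vertical chords. In a strip there are lower rays, short vertical rays pointing downwards, and upper rays.

Let $b(y)$ be the time at which $x_y$ reaches $\{x_2=1\}$. Regarding $h_0$ as a function of $x_2$, put
$$\Lambda(y)=\int_0^{b(y)}h_0(x_y(t))\big(1+tv''(y)\big)dt .$$
Then $\Lambda=-v''/30+O(\eta^2)$, with all derivatives. So for small $\eta$ we have $\Lambda>0$ when $l\le|y-c|\le2l$. Choose a smooth $\zeta\ge0$, supported in $|y-c|<2l$ and equal to $1$ for $|y-c|\le l$. Choose a smooth $\chi\ge0$ supported in $(\frac14,\frac12)$, with integral $1$. Define a function $\mu$ by
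$$\mu(x_y(t))=\frac{\zeta(y)\Lambda(y)\chi(t)}{1+tv''(y)} .$$
It is smooth, supported in $(c-3l,c+3l)\times(\frac15,\frac35)$, and nonnegative outside the strip. It tends to zero in $C^\infty$ as $\eta\to0$.

Put $h=h_0-\sum_i\mu_i$ for $x_2\ge0$, extend $h$ as an odd function of $x_2$, and let $f=1+h$. If the $\eta_i$ are small enough, then $f$ is smooth and positive, and $h$ has the sign of $h_0$.

We check that the mass can be moved forwards along the rays, which shows that $u$ is a potential. On an upper ray, $h$ is first positive and then negative, and $\int hJ=\Lambda-\Lambda=0$. The lower rays are symmetric. On the short rays $h$ is odd, and positive on the first half. On a vertical chord,
$$m(x_2)=-\int_{|x_2|}^1h,\qquad m(0)=\int_0^1\sum_i\mu_i\ge0 .$$
The sign pattern of $h$ then gives $m\ge0$.

Now let $0<t<\frac15$, and approach the point $(c+l,t)$. Put $\kappa=v''(c+l)$ and $\gamma=\int_0^1\mu(c+l,s)\,ds>0$. By \eqref{T}, the limits of $\sigma$ and of the second component $T_2$ from outside the strip are given by
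$$\sigma=T_2-t=\gamma+\int_0^th_0 .$$
The limits from inside are given by
$$(1+\kappa t)\sigma=\int_t^{T_2}(1+\kappa s)\,ds=\int_0^th_0(s)(1+\kappa s)\,ds .$$
All these limits are analytic in $t$ on $[0,\frac15]$, and the two sides differ at $t=0$. So $\sigma$ and $T$ jump at $(c+l,t)$ for all but finitely many $t\in(0,\frac15)$. Every point of $\mathcal C$ is a limit of points $c_i+l_i$. Hence the set $\mathcal C\times[\frac1{10},\frac15]$ has the required property.
\end{proof}

\section{Applications and perspectives}

The exponent in Theorem \ref{full} is optimal: when the rays are parallel, $T$ and $\sigma$ are in general no more regular than the densities across the rays \cite{CI,Dw}. The same papers show that $C^\alpha$ densities can produce points at which the exponent drops to $\alpha/(\alpha+2)$. Under (\textbf S), this can affect only a null part of the mass that is moved.

In the setting of Theorem \ref{dense}, the proof also identifies the only source of a singular set of positive measure. By Theorem \ref{local} and Lemma \ref{sard}, almost every ray which is not regular has an interior zero of $\sigma$ at which endpoints of other rays accumulate. In particular, the conclusions of Theorem \ref{full} hold whenever $\sigma$ is positive inside almost every ray.

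The following questions remain open.
\begin{itemize}
\item Is the singular set a null set for generic smooth densities, or for analytic ones? The densities of Section 5 are very special.
\item Can $X_k$ be chosen independently of $k$? In our proof, each new derivative along a ray uses the regularity of a further ray, through a common endpoint.
\item Under (\textbf S), can the Hausdorff dimension of the singular set be estimated?
\end{itemize}

\end{document}
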